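\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\B}{\mathfrak B}
\newcommand{\RS}{\mathfrak S}
\newcommand{\D}{\mathcal D}
\newcommand{\bn}{\mathbf n}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bff}{\mathbf f}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Fl}{Fl}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Strong asymptotics of multiple orthogonal polynomials]{Strong asymptotics of multiple orthogonal polynomials with complex weights, with application to Hermite--Pad\'e approximation of algebraic functions}
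\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove asymptotics of Szeg\H{o} type for multiple orthogonal polynomials with respect to any number of weights $f_je^{-NV_j}$, where the $V_j$ are complex polynomials and the $f_j$ are piecewise algebraic. No positivity, symmetry or general position is assumed. In particular, the number of spurious zeros stays bounded. As an application, Schmidt's theorem on simultaneous approximation holds with $\eps=0$ for algebraic power series in characteristic zero. The proof replaces local parametrices by plurisubharmonic norms, which are built from harmonic maps to Euclidean buildings on the two scales $N$ and $\log N$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix $m\ge1$. For a multi-index $\bn=(n_1,\dots,n_m)$, consider a nonzero polynomial $P$ of degree at most $|\bn|=\sum n_j$ with
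\begin{equation}\label{eq:ortho}
\int_{\Gamma_j}z^kP(z)f_j(z)e^{-NV_j(z)}\,dz=0,\qquad 0\le k<n_j,\quad 1\le j\le m.
\end{equation}
Here the $V_j$ are complex polynomials and the $f_j$ are piecewise algebraic; Section \ref{sec:poly} gives the precise setting. We describe $P$, and the associated polynomials of type I, with an error $O(1/N)$ when $N\to\infty$ and the differences $n_j-\alpha_jN$ remain bounded. The leading term is the product of an exponential, a Szeg\H{o} function, and a quotient of theta functions with a bounded number of zeros.

The case $m=1$, $f_1=1$, $V_1=z^4/4+tz^2/2$, $\Gamma_1=\R$ is the subject of Barhoumi's paper \cite{Bar}, where a formula of this kind is proved for $t$ in the two-cut region. For $m=1$, the theory of $S$-curves due to Stahl \cite{St}, Gonchar and Rakhmanov \cite{GR}, and Kuijlaars and Silva \cite{KuS} gives the distribution of the zeros. Strong asymptotics are then obtained by Riemann--Hilbert analysis, under assumptions on the local shape of the $S$-curve; see \cite{BM,BT} for polynomial potentials and \cite{AY} for algebraic functions.

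For $m\ge2$, Nuttall \cite{Nu} conjectured in 1984 that Hermite--Pad\'e polynomials are described by a scalar boundary value problem on an $(m+1)$-sheeted Riemann surface. For non-Hermitian problems, the results known to us concern special geometries. They include pairs of functions with two branch points each or with symmetric supports \cite{AKV,AVY}, functions meromorphic on a given $(m+1)$-sheeted surface \cite{Nu,KPSC}, a class of functions of degree four \cite{Su}, and the zero distribution for a cubic potential \cite{MS}. Even when the surface is known, a Riemann--Hilbert analysis needs a parametrix at each singular point, and there is no finite list of the singularities that can occur. Our main contribution is a local estimate, Theorem \ref{thm:local}, that holds at all of them.

\subsection{Connection to Diophantine approximation}
When all $V_j$ vanish, \eqref{eq:ortho} defines the Hermite--Pad\'e approximants to $f_1,\dots,f_m$ at infinity. Suppose that $1,f_1,\dots,f_m$ are algebraic and linearly independent over $\C(z)$. The functional form of Schmidt's theorem \cite{Ra,Os,Wa} says that, for polynomials $Q_j$ not all zero,
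\[
\ord_\infty(Q_0+Q_1f_1+\dots+Q_mf_m)\le(m+\eps)\max_j\deg Q_j+C(\eps).
\]
For $m=1$, the assertion that $\eps$ can be dropped is associated with Gonchar and the Chudnovskys, and it follows from \cite{AY} for functions in general position. We prove it for every $m$ and all algebraic functions (Theorem \ref{thm:schmidt}).

\subsection{Harmonic maps to buildings}
We obtain the Riemann surface from a harmonic map to a building. The analysis of such maps is due to Gromov, Korevaar and Schoen \cite{GS,KS}; see \cite{DM} for maps of infinite energy and \cite{BDM} for regularity in general buildings. Their relation to spectral curves and WKB asymptotics, and the use of paths with ordered velocities, come from Katzarkov, Noll, Pandit and Simpson \cite{KNPS}. Our existence proof follows the pattern of Simpson \cite{Si}, in which a failure of compactness produces a destabilizing subspace. Deriving asymptotics from a maximum principle is an idea of \cite{KPSC,Su}.

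One harmonic map controls the polynomials only up to factors $e^{o(N)}$. The obstacle to bounded factors is that the local jump matrices are not constant and may degenerate at a singular point. On the relevant scale their entries are powers of $N$, so the local problem is a new asymptotic problem with large parameter $\log N$. We solve it with a second harmonic map, to the Bruhat--Tits building of a field of Laurent series. The local problems of that map have constant jumps, and so the process stops.

\subsection{Overview}
Section \ref{sec:prelim} introduces the objects in the asymptotic formula, and Section \ref{sec:main} states the main results. Section \ref{sec:app} contains the Diophantine application. The harmonic maps are studied in Section \ref{sec:harm}. The local estimate and the main results are proved in Section \ref{sec:proofs}. Constants $C,c>0$ never depend on $N$.

\section{Preliminaries to the asymptotic analysis}\label{sec:prelim}

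\subsection{More on the polynomials}\label{sec:poly}
Let $V_j(0)=0$. The \emph{valley rays} of $V_j$ are the rays from $0$ on which its leading term is positive. They cut $\{|z|>\rho_0\}$ into the \emph{sectors of $V_j$}. If $V_j=0$, the only sector is the whole region. On each sector of $V_j$, let $f_j$ be a holomorphic branch of some algebraic function. We assume that the set $E$ of all finite singular points of these algebraic functions lies in $|z|<\rho_0$. Put
\[
\mathcal L_j(p)=\frac1{2\pi i}\sum_S\int_{\partial S}p(x)f_j(x)e^{-NV_j(x)}\,dx,
\]
where $S$ runs over the sectors of $V_j$. Piecewise constant $f_j$ give all linear combinations of contours that join valleys. For instance, the weight of \cite{Bar} corresponds to $f_1=1$ in the upper half-plane and $f_1=0$ in the lower one. Our only hypothesis is independence:
\begin{itemize}
\item[(I)] If $V$ is a polynomial, the $a_j$ are rational functions, and $\sum_{j:V_j=V}a_jf_j$ is the restriction of a single rational function, then all these $a_j$ vanish.
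\end{itemize}
Fix $\alpha_j>0$, put $\alpha=\sum\alpha_j$, and let $N\to\infty$ along a sequence for which all $n_j-\alpha_jN$ are bounded.

A polynomial of \emph{type II} is any $P\ne0$ with $\deg P\le|\bn|$ and $\mathcal L_j(x^kP)=0$ for $k<n_j$. Polynomials of \emph{type I} are any $Q_1,\dots,Q_m$, not all zero, with $\deg Q_j<n_j$ and $\sum_j\mathcal L_j(x^kQ_j)=0$ for $k<|\bn|-1$. Both exist by counting dimensions, and neither need be unique.

Let $C_j[p](z)=\mathcal L_j(p(x)/(x-z))$. By the Plemelj formula there is an entire function $\Phi_j[p]$ with $C_j[p]=\Phi_j[p]+pf_je^{-NV_j}$ for $|z|>\rho_0$. Define entire vector functions
\begin{align*}
\bQ&=\Big(\sum_j\Phi_j[Q_j],\ Q_1e^{-NV_1},\dots,Q_me^{-NV_m}\Big),\\
\bP&=\big(P,\ -e^{NV_1}\Phi_1[P],\dots,-e^{NV_m}\Phi_m[P]\big).
\end{align*}
Let $\epsilon_0,\dots,\epsilon_m$ be the standard basis, and set
\begin{equation}\label{eq:model}
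v_0=\bff=(1,f_1,\dots,f_m),\quad v_j=\epsilon_j,\qquad
\omega_0=-\alpha\log|z|,\quad\omega_j=\alpha_j\log|z|-\re V_j.
\end{equation}
The dual basis is $v_0^*=\epsilon_0^*$, $v_j^*=\epsilon_j^*-f_j\epsilon_0^*$. Orthogonality gives
\[
\bQ\cdot\bff=\sum_jC_j[Q_j]=O(z^{-|\bn|}),\qquad v_j^*\cdot\bP=-e^{NV_j}C_j[P]=e^{NV_j}O(z^{-n_j-1}).
\]
These estimates hold up to the rays, because the rays of integration can be rotated slightly. Hence, for each fixed $N$ and as $z\to\infty$,
\begin{equation}\label{eq:growth}
\bQ\cdot v_i=O\big(|z|^Ce^{N\omega_i}\big),\qquad v_i^*\cdot\bP=O\big(|z|^Ce^{-N\omega_i}\big).
\end{equation}
The implied constants depend on $N$, but the exponent $C$ does not.

\subsection{Filtrations and harmonic maps}
Let $\K$ be either a field with the trivial valuation ($\ord a=0$ for $a\ne0$), or the field $\C(\{z\})$ of convergent Laurent series with the order at $0$. Let $W$ be a $\K$-space of dimension $r$. A \emph{filtration} on $W$ is a function of the form
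\[
\chi\Big(\sum a_ie_i\Big)=\max_{a_i\ne0}(\chi_i-\ord a_i),\qquad\chi(0)=-\infty .
\]
We call $(e_i)$ an \emph{adapted basis} and the real numbers $\chi_i$ its \emph{weights}. The filtrations form a Euclidean building $\B(W)$. We use the following standard facts; see \cite{Pa,BE}.

\smallskip
(B1) Any two filtrations have a common adapted basis. The Euclidean distance between the weight vectors is a complete CAT(0) metric $d$, whose geodesics are the segments in such bases. The filtrations to which a given basis is adapted form a closed convex set. An adapted basis stays adapted if each $e_i$ is replaced by $e_i'$ with $\chi(e_i'-e_i)<\chi(e_i)$.

(B2) A filtration induces filtrations on $W^*$ and $\Lambda^kW$, with weights $-\chi_i$ and $\chi_I=\sum_{i\in I}\chi_i$. For a subspace $U$ with a chosen volume element $\eta$, put $\deg_U\chi=\chi(\eta)$. Put also
\[
D_k(\chi,\chi')=\max_{0\ne\eta\in\Lambda^kW}\big(\chi(\eta)-\chi'(\eta)\big).
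\]
This is the sum of the $k$ largest differences $\chi_i-\chi_i'$ in a common adapted basis. The maximum may be taken over any basis adapted to $\chi'$. The functions $\chi\mapsto\chi(\eta)$ are convex and Lipschitz, and therefore so is $D_k$ on $\B\times\B$. The function $\deg_W$ is affine. We say that $\chi$ is \emph{split} along a direct sum if it has an adapted basis drawn from the summands. For $W=U\oplus U'$ this is equivalent to $\chi(\eta)+\chi(\eta')=\chi(\eta\wedge\eta')$.

(B3) For the trivial valuation, the ordered weights $\lambda_1\le\dots\le\lambda_r$ are Lipschitz functions of $\chi$. If $\lambda_k<\lambda_{k+1}$, the subspace $F=\{\chi\le\lambda_k\}$ is the same for all nearby filtrations. Near $\chi$, restriction and passage to the quotient identify $\B(W)$ isometrically with $\B(F)\times\B(W/F)$, and adapted bases of the factors lift to adapted bases.

(B4) Let $\K=\C(\{z\})$, and let $b$ be a basis adapted to $\chi$ with weights in $[0,1)$. Extension of scalars from the complex span of $b$ embeds $\B(\C^r)$ isometrically in $\B(W)$, and the image contains a neighbourhood of $\chi$. Indeed, for $\chi'$ near $\chi$ take a common adapted basis with $\chi$-weights in $[0,1)$. The $\chi$-leading part of each vector is a constant combination of the $b_i$, and by (B1) the remainder may be dropped.

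\smallskip
A map from a plane domain to $\B(W)$ is \emph{harmonic} if it locally minimizes the Korevaar--Schoen energy $\mathsf E$. The same definition applies to sections of the flat bundle of buildings attached to a local system. The following results hold for all complete CAT(0) targets.

\smallskip
(H1) On a smoothly bounded domain, the Dirichlet problem with data of finite energy has a unique solution \cite[\S\S2.2, 2.6, 2.7]{KS}. For Lipschitz data it is continuous up to the boundary \cite{Se}. The midpoint $w$ of $u$ and $v$ satisfies $2\mathsf E(w)\le\mathsf E(u)+\mathsf E(v)-\frac12\int|\nabla d(u,v)|^2$.

(H2) A harmonic map satisfies $\Delta d(u,\chi)^2\ge2|\nabla u|^2$. Its Lipschitz constant on a disc of radius $\rho/2$ is at most $C\rho^{-1}\mathsf E^{1/2}$, where $\mathsf E$ is its energy on the concentric disc of radius $\rho$ \cite{GS,KS}. Consequently this constant is at most $C\rho^{-1}\sup d(u,\chi)$.

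(H3) A convex Lipschitz function of a harmonic map is subharmonic (Fuglede; see \cite{LS}). This applies also to pairs of harmonic maps.

\smallskip
A point is \emph{regular} for $u$ if one basis is adapted to $u$ throughout a neighbourhood of it. The weights $H_i$ are then harmonic, since each is subharmonic and their sum is harmonic. Conversely, a map with a fixed adapted basis and harmonic weights is harmonic.

\subsection{Riemann surface}
Let $X=\C\setminus E$. The algebraic functions unramified over $X$ form a locally constant sheaf of fields $\mathcal K$, to which we give the trivial valuation. Put $\mathcal W=\mathcal K^{m+1}$.

For large $|z|$, let $g(z)$ be the filtration with basis $v_i$ and weights $\omega_i(z)$ from \eqref{eq:model}. Across a valley ray, $\bff$ jumps by a combination of vectors $\epsilon_j$ with $\omega_j<\omega_0$. So $g$ has no jump, and it is harmonic near $\infty$. On $|z|\le\rho_0$ let all weights of $g$ equal $-\sum\re V_j/(m+1)$, and in between interpolate along geodesics. Then $\deg_{\mathcal W}g=-\sum\re V_j$ everywhere.

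\begin{proposition}\label{prop:surface}
Assume \emph{(I)}. There are a harmonic section $h$ of $\B(\mathcal W)$ over $X$, at bounded distance from $g$, and a finite set $\Sigma\supset E\cup\{\infty\}$ with the following properties.
\begin{itemize}
\item[(a)] Finitely many \emph{charts}, each a disc or a sector with vertex in $\Sigma$, cover $\overline\C\setminus\Sigma$. Each chart carries a basis $e_0,\dots,e_m$ of $\mathcal W$ adapted to $h$. Off $\Sigma$, these vector functions are holomorphic and pointwise independent.
\item[(b)] The weights $H_i=h(e_i)$ are bounded near the finite points of $\Sigma$. Near $\infty$ they can be numbered so that $H_i=\omega_i+O(1)$.
\item[(c)] The germs of the $H_i$ are distinct and form a connected $(m+1)$-sheeted covering $\RS^\circ$ of $\overline\C\setminus\Sigma$.
\end{itemize}
\end{proposition}

The proof is in Section \ref{sec:surface}. Filling in the punctures of $\RS^\circ$ gives a compact surface $\RS$. The $H_i$ are the branches of one harmonic function $H=\re G$ on $\RS^\circ$, where $G$ is an abelian integral with purely imaginary periods. A subscript $i$ will denote the value on the $i$-th sheet over a chart, and $\xi$ will denote a local coordinate at a puncture.

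\subsection{Szeg\H{o} function}
On a component of the overlap of two charts, number the sheets consistently and write $e_i'=\sum_ja_{ij}e_j$. If $j\ne i$ and $a_{ij}\ne0$, then $H_j\le H_i$, and so $H_j<H_i$ by the maximum principle. Thus $(a_{ij})$ is triangular after reordering. Its diagonal entries are the transition functions of a line bundle on $\RS^\circ$.

If $\kappa=\xi^ae^{\ell(\xi)}$, with $a$ real and $\ell$ holomorphic at $0$, then
\begin{equation}\label{eq:psi}
\psi=\re\frac{\frac a2\log^2\xi+\ell(\xi)\log\xi}{2\pi i}
\end{equation}
is harmonic, increases by $\log|\kappa|$ after one turn, and is $O(\log|\xi|)$ on sectors. Take for $\kappa$ the product of the transition functions around a puncture, passing to a finite cover and averaging if they are ramified. This gives a flat metric on the line bundle near each puncture. Extend it smoothly, and remove its curvature by solving a Poisson equation on $\RS$ with a logarithmic pole at one puncture.

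The \emph{Szeg\H{o} function} $\D$ is a holomorphic section of length one for this metric. It is multivalued with unimodular multipliers, it has no zeros, and
\[
\D_i'=a_{ii}\D_i,\qquad\log|\D_i|=O(\log|\xi|).
\]

\subsection{Theta functions}
Let $\mathcal F_A$ be the set of multivalued holomorphic functions $\Theta$ on $\RS^\circ$ such that $|\Theta|$ is single-valued, is $O(|\xi|^{-A})$ at the punctures, and has maximum $1$ on a fixed closed disc. The differential $d\log\Theta$ has simple poles and imaginary periods, so it is determined by its residues. Hence $\Theta$ is a product of powers of prime forms and an exponential of the Abel map. This is the usual quotient of theta functions.

The residues sum to zero and are at least $-A$ at the punctures. So the number of zeros of $\Theta$ and its exponents at the punctures are bounded in terms of $A$. Up to a bounded constant, $\log|\Theta|$ is the potential of a measure of bounded mass on the connected surface $\RS$. Therefore $\mathcal F_A$ is a compact normal family, and none of its members vanishes on an open set.

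\section{Main results on asymptotics of the polynomials}\label{sec:main}

\begin{theorem}\label{thm:main}
Assume \emph{(I)}, and let $N\to\infty$ with all $n_j-\alpha_jN$ bounded. There is $A$ with the following property. Any polynomials of types I and II can be multiplied by constants so that, for some $\Theta_\bn,\Theta_\bn^*\in\mathcal F_A$,
\begin{equation}\label{eq:main}
\bQ\cdot e_i=e^{NG_i}\big(\D_i\Theta_{\bn,i}+O(N^{-1})\big),\qquad
e_i^*\cdot\bP=e^{-NG_i}\big(\D_i^{-1}\Theta^*_{\bn,i}+O(N^{-1})\big).
\end{equation}
These formulas hold for $0\le i\le m$, locally uniformly off $\Sigma$ in each chart. The multipliers of $\Theta_\bn$ and $\Theta_\bn^*$ cancel those of $e^{NG}\D$ and $e^{-NG}\D^{-1}$, respectively.
\end{theorem}

Formulas for the polynomials themselves follow by a change of basis that does not depend on $N$. For example, if $e_{i0}$ is the zeroth entry of $e_i$, then
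\begin{equation}\label{eq:P}
P=\sum_{i=0}^me_{i0}\,e^{-NG_i}\big(\D_i^{-1}\Theta^*_{\bn,i}+O(N^{-1})\big).
\end{equation}
This is valid both on and off the curves where the zeros accumulate. The function $\gamma=\max\{-H_i:e_{i0}\not\equiv0\}$ is the value of the dual filtration on $\epsilon_0^*$, so it does not depend on the chart. It is subharmonic in $\C$ and equals $\alpha\log|z|+O(1)$ near $\infty$. Put $\mu=\frac1{2\pi}\Delta\gamma$.

\begin{theorem}\label{thm:zeros}
The measure $\mu$ has compact support. There is a number $\nu$ such that every neighbourhood of $\operatorname{supp}\mu$ contains at least $|\bn|-\nu$ zeros of $P$ once $N$ is large. In particular, $|\bn|-\deg P$ and the number of spurious zeros are bounded.
\end{theorem}

\begin{remark}
The condition on the multipliers is a Jacobi inversion problem for the zeros of $\Theta_\bn$. Their number may exceed the genus, and we do not claim that this condition determines them. For the weight of \cite{Bar}, Theorem \ref{thm:main} covers every $t\in\C$, including the three-cut region and the phase boundaries, but it is less explicit than the two-cut formula given there. The constants are not claimed to be uniform in $V_j$, $f_j$ or $\alpha_j$.
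\end{remark}

\section{Application to Hermite--Pad\'e approximation}\label{sec:app}

\begin{theorem}\label{thm:schmidt}
Let $k$ be a field of characteristic zero. Let $f_1,\dots,f_m\in k((1/z))$ be algebraic over $k(z)$, with $1,f_1,\dots,f_m$ linearly independent over $k(z)$. There is $C$ such that
\begin{align}
\ord_\infty(Q_0+Q_1f_1+\dots+Q_mf_m)&\le m\max_{j\ge1}\deg Q_j+C,\label{eq:S1}\\
\min_j\ord_\infty(Pf_j-P_j)&\le\tfrac1m\deg P+C\label{eq:S2}
\end{align}
for all polynomials over $k$ with $(Q_1,\dots,Q_m)\ne0$ and $P\ne0$.
\end{theorem}

Counting dimensions shows that both bounds are sharp up to the constant. In other words, every such algebraic point is badly approximable.

\begin{proof}
The coefficients of the $f_j$ lie in a finitely generated field, and the existence of approximations of given degree and order is unaffected by extending $k$. So we may take $k=\C$, and then the series converge. Take $V_j=0$, $\alpha_j=1$ and $n_j=N=n$. Condition (I) is the assumed independence.

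For \eqref{eq:S1}, let $n=1+\max_{j\ge1}\deg Q_j$ and let $R$ be the linear form. We may assume $\ord_\infty R\ge mn$. Then the $Q_j$ are of type I and $R=\bQ\cdot\bff$. Near $\infty$ we have $h(\bff)=-m\log|z|+O(1)$, while $H_j=\log|z|+O(1)$ for $j\ge1$. So $\bff=ae_0$ in each chart at $\infty$, with $a\ne0$ algebraic. After normalization,
\[
Re^{-nG_0}=a\big(\D_0\Theta_{\bn,0}+O(1/n)\big).
\]
Since $G_0+m\log z$ is holomorphic at $\infty$, so is the left side, and it vanishes there to order $\ord_\infty R-mn$. On a large circle the right sides are bounded, and no subsequence tends to zero. By the theorems of Montel and Hurwitz, $\ord_\infty R-mn$ is bounded along any sequence with $n\to\infty$. For fixed $n$ it is bounded as well, because the forms $R$ are nonzero and lie in a space of finite dimension.

For \eqref{eq:S2}, let $n+1$ be the left side. If $\deg P\le mn$, then $P$ is of type II, and Theorem \ref{thm:zeros} gives $\deg P\ge mn-C$. If $\deg P>mn$, there is nothing to prove.
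\end{proof}

\section{On harmonic filtrations}\label{sec:harm}

\subsection{Regularity}

\begin{proposition}\label{prop:reg}
The non-regular points of a harmonic map $u$ from a plane domain to $\B(W)$ form a closed countable set. The coefficients of $\prod_i(y-y_i)$, where $y_i=2\partial H_i$ at regular points, extend holomorphically to the whole domain.
\end{proposition}

\begin{proof}
By (B4) we may assume that the valuation is trivial. We use induction on $r$, the case $r=1$ being clear. After subtracting $\frac1r\deg_Wu$, the weights sum to zero. Let $Z$ be the closed set where they all vanish. Off $Z$ there is a gap between two weights, so by (B3) and induction only countably many points off $Z$ are non-regular.

For $\tau\in\C$, let $a_k^\tau$ be the sum of the $k$ largest numbers $\re(\tau y_i)$ off $Z$, and let it be zero on $Z$. As $t\downarrow0$,
\[
t^{-1}D_k\big(u(z+t\tau),u(z)\big)\to a_k^\tau(z)
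\]
almost everywhere and locally boundedly. On $Z$ this holds because the Lipschitz weights have zero derivative almost everywhere there. By (H3), $a_k^\tau$ is subharmonic as a distribution. So it lies in the algebra $W^{1,1}_{\rm loc}\cap L^\infty_{\rm loc}$, and so does
\[
\sum_i\big(\re(\tau y_i)\big)^l=\sum_k(a_k^\tau-a_{k-1}^\tau)^l .
\]
The power sum $p_l=\sum y_i^l$, extended by zero on $Z$, is a finite linear combination of these functions for various $\tau$. We have $\bar\partial p_l=0$ almost everywhere off $Z$. The same holds on $Z$, since a Sobolev function has zero gradient almost everywhere on its zero set. By Weyl's lemma, $p_l$ is holomorphic.

If all $p_l$ vanish, the weights are constant and we are done. Otherwise $Z$ has measure zero. Off a discrete set, the roots $y_i$ are locally holomorphic and any two are identical or nowhere equal. Let $z_0\in Z$ lie off this set. The roots sum to zero and are not all identically zero, so we may assume $y_1(z_0)\ne0$. Let $B$ be a small square about $z_0$ in the coordinate $\int y_1\,dz$, and put $\tilde H_i=\re\int_{z_0}^zy_i\,dz$.

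In a component $\Omega$ of $B\setminus Z$, the regular points form a connected dense set. By analytic continuation, the weights in $\Omega$ are $\tilde H_i+c_i(\Omega)$ for some constants $c_i(\Omega)$. Hence $\partial\Omega\cap B$ lies in the vertical segment $\tilde H_1=-c_1(\Omega)$, and $\Omega$ contains each side of this segment that it meets. So there are at most two components. Since $Z$ is nowhere dense, either one component is dense or two components are the sides of one segment. In both cases $z_0\in\overline\Omega$, and so all $c_i(\Omega)$ vanish.

Thus the weights on $B$ are the $\tilde H_i$. Distinct $\tilde H_i$ agree along finitely many smooth analytic arcs, which near $z_0$ coincide or meet only at $z_0$. Any other point near $z_0$ has a neighbourhood that these arcs cut into at most two pieces. By (B3), the flag of $u$ is constant on each piece. A basis adapted to both flags shows that the point is regular. So $z_0$ is not a limit of non-regular points, and these points form a countable set.
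\end{proof}

\subsection{Paths and sectors}
Call a path $x\mapsto u_x$ in $\B(W)$ \emph{flat} if it locally has an adapted basis with real-analytic weights. The derivatives of the weights are its \emph{velocities}. A harmonic map is flat along every analytic arc that avoids the non-regular points.

Along a flat path, $u_x(\eta)$ and $D_k(u_x,\chi)$ are locally maxima of finitely many functions $H_I+\text{const}$, with $|I|=k$. This gives the following rule.
\begin{itemize}
\item[($*$)] The derivative of either function is a sum of $k$ velocities, and it varies continuously except for upward jumps. The derivative of $D_k(u_x,u_a)$ starts at $x=a$ from the largest such sum.
\end{itemize}

\begin{lemma}\label{lem:sector}
Let $u$ be a harmonic section over a punctured disc about $0$, for the trivial valuation, with weights $O(|z|^{-C})$. After a substitution $z\mapsto z^q$, the weights have the form $H_i=\re\phi_i+\beta_i\log|z|$, with $\phi_i\in\C(\{z\})$ and $\beta_i\in\R$. A smaller punctured disc is covered by finitely many sectors, on each of which one basis is adapted to $u$.
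\end{lemma}

\begin{proof}
By (H2), the polynomial of Proposition \ref{prop:reg} is meromorphic at $0$. After a substitution its roots $y_i$ are meromorphic too. By continuation through the regular set, the weights are $\re\int y_i\,dz$ plus constants. They are finitely valued, so the residues are real.

Fix a direction $\theta_0$. Choose a non-real $\tau$ such that each nonconstant $H_i-H_j$ has nonzero derivative along the spirals $x\mapsto ze^{\tau x}$, for small $z$ with argument near $\theta_0$. Take a narrow sector about $\theta_0$ such that, near $0$, the order of the weights is constant on each edge. By (B3) the flag is constant on each edge. Let $(e_i)$ be adapted to both flags.

Let $[a,b]$ parametrize a spiral arc that crosses the sector and avoids the non-regular points. Along it any two velocities are identical or strictly ordered. By ($*$), $D_k(u_b,u_a)$ is the integral of the sum of the $k$ largest velocities. Number the $e_i$ so that $u_b(e_i)-u_a(e_i)$ decreases. Then $u_x(e_1\wedge\dots\wedge e_k)$ must have the largest possible derivative at every $x$, and $u_x(e_{k+1}\wedge\dots\wedge e_r)$ the smallest. Their sum therefore remains equal to $\deg_Wu_x$. As this holds for all $k$, (B2) shows that the basis is adapted along the arc. Such arcs are dense in the sector near $0$.
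\end{proof}

\begin{lemma}\label{lem:split}
Let $u^n,g^n:[-1,1]\to\B(W)$ be flat paths at uniformly bounded distance from each other, and let $\Lambda_n\to\infty$. Suppose that the velocities of $u^n$, divided by $\Lambda_n$, converge uniformly to constants. Suppose that $g^n$ is split along $W=\bigoplus_\sigma W_\sigma$, with velocities $\Lambda_n(\sigma+o(1))$ on $W_\sigma$, uniformly. Then those constants are the numbers $\sigma$, with multiplicities $\dim W_\sigma$, and $u^n_0$ is split along this decomposition for large $n$.
\end{lemma}

\begin{proof}
After division by $\Lambda_n$, the sums of $k$ velocities cluster near finitely many values. By ($*$), a derivative can pass only to a higher cluster. So $D_k(u^n_1,u^n_{-1})/2\Lambda_n$ tends to the sum of the $k$ largest constants. The same applies to $g^n$, which proves the first claim.

Let $U=\bigoplus_{\sigma\le\sigma_0}W_\sigma$ have dimension $k$, and let $U'$ be the sum of the other summands. Since $\deg_Uu^n-\deg_Ug^n$ is bounded, the mean slope of $\deg_Uu^n$ on $[\frac12,1]$ is asymptotically that of the lowest cluster. By ($*$), its slope is in the lowest cluster on $[-1,\frac12)$.

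Take a basis $(e_i)$ adapted to $u^n$ near $x=0$. It follows that the maximum defining $\deg_Uu^n_0$ is attained only by the set $I$ of the $k$ slowest indices. By Cramer's rule, $U$ has a basis $e_i'$, $i\in I$, with $u_0^n(e_i'-e_i)<u_0^n(e_i)$. The same argument applies to $U'$ and the complement of $I$, using $[-1,-\frac12]$. By (B1), $u_0^n$ is split along $U\oplus U'$. This holds for every $\sigma_0$.
\end{proof}

\subsection{Existence}
In this subsection $X$ is any sphere with finitely many punctures, at least one. Consider a local system on $X$, identified with a fixed space $W$ on the universal cover. If a function $\varphi$ changes by constants under deck transformations, define its flux by
\[
\Fl_t(\varphi)=\sum_{\rm punctures}\int_0^{2\pi}\big(\varphi(e^{-t-1+i\theta})-\varphi(e^{-t+i\theta})\big)\,d\theta
\]
in local coordinates. By Green's formula, $\Fl_t(\varphi)\ge0$ if $\varphi$ is subharmonic.

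\begin{proposition}\label{prop:exist}
Let $g$ be a locally Lipschitz section that is harmonic near the punctures, with $\deg_Wg$ harmonic on $X$. Let $\chi=g(z_0)$ for a point $z_0$ of the cover. Then either there is a harmonic section at bounded distance from $g$, or there are $0<k<r$ and decomposable $\eta_j\in\Lambda^kW$, with $\chi(\eta_j)$ bounded, such that:
\begin{itemize}
\item[(i)] each deck transformation sends $\eta_j$ to $a_j\eta_j+\eta_j'$, where $a_j\in\K$ and $\chi(\eta_j')\to-\infty$;
\item[(ii)] for each large $t$, we have $\Fl_t(g(\eta_j))\le0$ for all large $j$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $X_j$ be $X$ with the discs $|\xi|<e^{-j}$ removed. Let $u_j$ be harmonic on $X_j$ and equal to $g$ elsewhere. Then $\deg_Wu_j=\deg_Wg$. By (H3), the maximum $M_j$ of $d(u_j,g)$ is attained on a fixed compact set. Passing to a subsequence, we have two cases.

\emph{Case 1: $M_j$ is bounded.} For a section $v$ equal to $g$ off a compact set, let $\mathcal E(v)$ be the difference of the energies of $v$ and $g$ on that set. Then $\mathcal E(u_j)$ decreases to $\inf\mathcal E$. To see that this infimum is finite, fix a large $j_0$. Replace $u_j$ by $g$ on $X_{j_0}$, and interpolate on $X_{j_0+1}\setminus X_{j_0}$. By (H2) this changes $\mathcal E$ by a bounded amount. The result has $\mathcal E\ge0$, because $g$ minimizes energy on the remaining annuli.

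The $L^2$ sections, for a finite smooth measure, form a complete CAT(0) space. In it, the closures of the sets $\{v:\mathcal E(v)\le\inf\mathcal E+1/n,\ d(v,g)\le\sup M_j\}$ are nested, nonempty, bounded and convex. They therefore have a common point $u$ \cite[\S2.1]{Ba}. Thus $u$ is the $L^2$ limit of a minimizing sequence $v_n$.

Let $v_n'$ be the harmonic replacement of $v_n$ on a disc. By (H1) and the Poincar\'e inequality, $d(v_n,v_n')\to0$ in $L^2$. As $d(v_n',v_l')$ is subharmonic, $v_n'\to u$ locally uniformly. Comparison with the solution of the Dirichlet problem on a smaller disc shows that $u$ is harmonic.

\emph{Case 2: $M_j\to\infty$.} By (H2), a subsequence of $d(u_j,\chi)/M_j$ converges locally uniformly on the cover. The limit is subharmonic and attains its maximum $1$, so it is constant. By (H2) again, $u_j$ has oscillation $o(M_j)$ on compact sets.

Take a basis adapted to $\chi$ and $u_j(z_0)$, with the differences $\chi(e_i)-u_j(z_0)(e_i)$ in decreasing order. They sum to zero, so along a subsequence there is a gap of at least $cM_j$ after the $k$-th, for some fixed $k$. Let $\eta_j$ be a multiple of $e_1\wedge\dots\wedge e_k$ with $\chi(\eta_j)$ bounded.

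Let $z$ stay in a compact set and $\chi'$ in a bounded set, and let $\eta$ attain the maximum in $D_k(\chi',u_j(z))$. Then $\eta$ attains $D_k(\chi,u_j(z_0))$ up to $o(M_j)$. Write $\eta=a\eta_j+\eta'$, with $\eta'$ in the span of the other basis wedges. The gap forces $\chi(\eta')\le\chi(\eta)-cM_j/2$. The image of $\eta_j$ under a deck transformation is such a maximizer, which proves (i).

Moreover, $\eta'$ affects neither $\chi(\eta)$ nor $\chi'(\eta)$. Hence, on compact sets and for large $j$,
\[
D_k(g,u_j)=D_k(\chi,u_j)+g(\eta_j)-\chi(\eta_j).
\]
By (i), all terms change by constants under deck transformations. The left side is nonnegative, subharmonic near the punctures, and zero on $\partial X_j$. So its circular means decrease towards each puncture, and its flux is at most zero. The first term on the right is subharmonic. This proves (ii).
\end{proof}

\subsection{Proof of Proposition \ref{prop:surface}}\label{sec:surface}
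Suppose that the second alternative of Proposition \ref{prop:exist} holds. The valuation is trivial, so $\eta_j'=0$ for large $j$, and $\eta_j$ defines a proper nonzero local subsystem $U\subset\mathcal W$. Call a set of indices $I$ \emph{admissible} in a sector if $(v_i^*)_{i\in I}$ restricts to a basis of $U^*$ there. Then $\deg_Ug=\max\omega_I$ over admissible $I$. Only finitely many such functions occur, and the points of $E$ contribute no flux. To contradict (ii), it is therefore enough to show that the mean of $\deg_Ug$ over $|z|=\rho$ tends to $+\infty$.

This is clear if some $I$ with $0\notin I$ is admissible in all sectors, as happens when $\epsilon_0^*$ vanishes on $U$. Otherwise choose $I\ni0$ such that $(\epsilon_i^*)_{i\in I}$ is a basis of $U^*$. This set is admissible in all sectors, and $\omega_I$ has mean $O(\log\rho)$. Take $l\notin I$. On $U$ we have $\epsilon_l^*=\sum_{i\in I}a_i\epsilon_i^*$, where the $a_i$ are single-valued and hence rational. So
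\[
v_l^*=\Big(a_0+\sum_{j\in I\setminus0}a_jf_j-f_l\Big)v_0^*+\sum_{j\in I\setminus0}a_jv_j^*\qquad\text{on }U.
\]
If $a_j\ne0$ for some $j\ge1$ with $V_j\ne V_l$, we may exchange $j$ for $l$. This gains $\max(0,\omega_l-\omega_j)$, whose mean is at least $c\rho$. If there is no such $j$, then by (I) the bracket is nonzero on some sector $S$ of $V_l$, and on $S$ we may exchange $0$ for $l$. For $V_l=0$ this gives a set without $0$ that is admissible everywhere. For $V_l\ne0$ the gain is at least $c\rho$ on a subsector of $S$. Thus $h$ exists.

Apply Lemma \ref{lem:sector} at each point of the sphere. By compactness there are finitely many non-regular points, and finitely many charts suffice. Let $\Sigma$ consist of $E$, $\infty$, the non-regular points, and the finitely many points where one of the algebraic bases has a pole or degenerates. This gives (a).

The multisets of weights of $h$ and $g$ are at bounded distance. Along a generic ray, a difference of two of the functions $H_i,\omega_j$ tends to $\pm\infty$ unless it is bounded near $\infty$. This gives (b).

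For (c), sum the distinct germs in one component of $\RS^\circ$. The sum is single-valued and locally bounded, so it is harmonic in $\C$. It equals $\omega_I+O(1)$ near $\infty$, where $|I|$ is the degree of the component. Its circular means are constant, so the coefficient of $\log|z|$ in $\omega_I$ vanishes. This forces $I=\{0,\dots,m\}$. \qed

\section{Proofs of Theorem \ref{thm:main} and Theorem \ref{thm:zeros}}\label{sec:proofs}

\subsection{Local problem}
Let $\K=\C(\{z\})$. A \emph{system} of rank $r$ consists of:
\begin{itemize}
\item functions $H_i=\re\phi_i+\beta_i\log|z|$, $1\le i\le r$, with $\phi_i\in\K$ and $\beta_i\in\R$;
\item open sectors $S_1,\dots,S_L$ covering a punctured disc, of which only cyclically consecutive ones overlap;
\item matrices $J^l\in GL_r(\K)$ such that $J^l_{ij}\ne0$ implies $H_j\le H_i$ on $S_l\cap S_{l+1}$.
\end{itemize}
The relations $x^{l+1}=J^lx^l$ define a holomorphic vector bundle on a punctured disc. Over $S_l$ put
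\[
|x|_N=\max_i|x_i^l|e^{-NH_i}.
\]
The inverse of $J^l$ satisfies the same condition as $J^l$. So on an overlap the two expressions agree up to factors $|z|^{\pm C}$, uniformly in $N$.

A continuous norm on the bundle is \emph{plurisubharmonic} (psh) if $\log\|x(z)\|$ is subharmonic for every local holomorphic section $x$. A family of norms $\|\cdot\|_N$ is \emph{good} on a region, which may depend on $N$, if for all large $N$ it is psh there and
\[
|z|^C|x|_N\le\|x\|_N\le|z|^{-C}|x|_N .
\]

\begin{theorem}\label{thm:local}
Every system has a good family of norms on a punctured disc that does not depend on $N$.
\end{theorem}

In the proof we may shrink the disc and the sectors, and add the same function to all $H_i$. We may change coordinates on a sector by a matrix in $GL_r(\K)$ that satisfies the above condition on that sector. We may also substitute $z\mapsto z^q$, since a good norm descends by taking the maximum over the $q$ preimages.

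\subsection{Gluing}
The maximum of psh norms defined on different open sets is psh, provided that each is dominated by another near the boundary of its own set. We use this device of Richberg \cite{Ri} in three forms.

\smallskip
(G1) \emph{Let psh norms be given on the parts of the $S_l$ in an annulus within $|z|<1$. If their logarithms differ by at most $2|z|^\delta$ on overlaps, with $\delta>0$ fixed, there is a psh norm on the annulus within a constant factor of them.}

Choose smooth $\vartheta_l(\arg z)\in[-3,0]$, equal to $-3$ near the edges of $S_l$, with $\max_l\vartheta_l=0$. For large $C$, the function $|z|^\delta(\vartheta_l+C)$ is subharmonic. Multiply the $l$-th norm by its exponential and take the maximum.

(G2) \emph{Good norms on two annuli that overlap in $\varrho^{1+\eps}<|z|<\varrho$ yield a good norm on the union. Here $\varrho$ may depend on $N$, and $\eps>0$ is fixed.}

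On the overlap the two norms agree up to $\varrho^{\pm C}$. Multiply the inner one by $(\varrho^{1+\eps/2}/|z|)^A$, with $A>2C/\eps$, and take the maximum.

(G3) \emph{Fix a finite open cover of the punctured $\zeta$-plane with relatively compact overlaps. Psh norms on its members, with ratios at most $C$ on overlaps, yield a psh norm within a factor $C'(1+|\zeta|)^{C'}$ of them.}

Choose smooth $\vartheta_l\in[-1,0]$, equal to $-1$ near the boundary of the $l$-th set and locally constant off a compact set, with $\max_l\vartheta_l=0$. Use the factors $e^{A\vartheta_l}(1+|\zeta|^2)^{A'}$ with $A'\gg A\gg1$. The same proof works on any large annulus, with the same constants.

\subsection{Reduction to homogeneous systems}\label{sec:reduce}
We use induction on $r$. If $r=1$, we may assume that only one transition function $\kappa$ differs from $1$. Then $|x|e^{\psi-NH_1}$ is good, with $\psi$ from \eqref{eq:psi}.

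Call a system \emph{reducible} if all $J^l$ are block triangular for one fixed nontrivial partition of the indices. The two diagonal blocks have good norms by induction. Multiply the norm on the invariant block by a high power of $|z|$, and take the maximum of the two. The off-diagonal blocks then have operator norm at most $|z|$, and (G1) gives a good norm.

If all $H_i$ are equal, we may assume that only one $J^l$ differs from the identity. After a substitution it can be made triangular, so this case is settled too.

In the remaining cases, subtract $H_1$ from all $H_i$ and discard imaginary constants in the $\phi_i$. Consider the dominant term that occurs in any $H_i$, from the list
\[
z^s\ (s<0),\qquad\log|z|,\qquad1,\qquad z^s\ (s>0).
\]
Group the indices by the coefficient $c_i$ of this term. There are at least two groups. If the term is $\log|z|$ or $1$, the groups are ordered in the same way on all overlaps, and the system is reducible.

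Suppose that the term is $z^s$. Shrink the overlaps to avoid the directions where $\re((c_i-c_j)z^s)=0$ with $c_i\ne c_j$. The diagonal blocks of the $J^l$ define systems of lower rank, which have good norms. In these norms the remaining entries have size at most
\[
|z|^{-C}\exp(-cN|z|^s).
\]
If $s<0$, then (G1) applies on the whole punctured disc and we are done. If $s>0$, it gives a good norm on $N|z|^s>N^{\eps}$, for any fixed $\eps>0$. On $|z|<N^{-1/(s+1)}$, replacing $H_i$ by $\re(c_iz^s)$ changes $|\cdot|_N$ by a bounded factor. By (G2), it remains to treat \emph{homogeneous} systems, for which
\[
H_i=\re(c_iz^s),\qquad s>0,\qquad\textstyle\sum c_i=0.
\]
For these, the case of equal $H_i$ gives a good norm on $N|z|^s<1$. So, by (G2) again, it suffices to find a good norm on
\begin{equation}\label{eq:middle}
N^{-\eps}<N|z|^s<N^\eps
\end{equation}
for a single $\eps>0$.

\subsection{Constant jumps}\label{sec:const}
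Suppose that all $J^l$ are constant. The reductions above preserve this property. For a homogeneous system put $Nz^s=N_0\zeta^s$, with $N_0$ large and fixed. In the variable $\zeta$ the problem does not depend on $N$.

Near $\zeta=0$ use the case of equal $H_i$. Near $\zeta=\infty$ use the case $s<0$ in the variable $1/\zeta$. In between use $|\cdot|_N$ on each sector. Then (G3) gives a psh norm within a factor $C[\zeta]^C$ of $|\cdot|_N$, where $[\zeta]=\max(|\zeta|,|\zeta|^{-1})$. It is good on \eqref{eq:middle}. This proves Theorem \ref{thm:local} for constant jumps, in every rank.

\subsection{The second harmonic map}
Now consider a general homogeneous system. Regard the elements of $\K$ as constants, with the valuation $\ord$. Extend the sectors to the punctured plane of a new variable $\zeta=|\zeta|e^{i\theta}$. The relations $e_i^{l+1}=\sum_jJ^l_{ij}e_j^l$ define a local system $W$ of $\K$-spaces on this plane.

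We first construct a section $g$ of $\B(W)$. After a substitution and changes of basis within the groups of equal $c_i$, the block diagonal part of $J^l$ is the identity for $l<L$ and is in Jordan form for $l=L$. Let $\kappa_i$ be its eigenvalues, and put $a_i=\ord\kappa_i/2\pi$. Rescale the basis so that the off-diagonal entries of each Jordan block have higher order than its eigenvalue. Then the weights
\[
\re(c_i\zeta^s)+a_i\theta
\]
in the bases $e^l$ define the same filtration on each overlap when $|\zeta|$ is large. This defines $g$ near $\infty$.

Near $0$, use in the same way a Jordan basis for the monodromy of $W$, with weights linear in $\theta$. After adding a constant, $\deg_Wg$ is the same linear function of $\theta$ at both ends. Interpolate along geodesics in between.

\begin{lemma}\label{lem:second}
Either the system is reducible, after a substitution and permitted changes of coordinates, or there is a harmonic section $u$ at bounded distance from $g$.
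\end{lemma}

\begin{proof}
Let $\eta_j$ be as in the second alternative of Proposition \ref{prop:exist}. Along a subsequence, each Pl\"ucker coordinate of $\eta_j$ in each basis $e^l$ has an order that is constant or tends to $+\infty$. Consider the polynomial equations which say that $\eta$ is decomposable, that it is an eigenvector of the monodromy, that its coordinates of the first kind are invertible, and that the others vanish. By (i), they have bounded approximate solutions with errors tending to zero. So they do not generate the unit ideal.

By the Nullstellensatz and Puiseux's theorem, they have a solution over some $\C(\{z^{1/q}\})$. It defines a subspace $F$ invariant under the monodromy. On $S_l$ let $\varphi=\max_I\sum_{i\in I}\re(c_i\zeta^s)$, where $I$ runs over the nonzero Pl\"ucker coordinates of $F$. This is $\deg_F$ of the filtration with weights $\re(c_i\zeta^s)$ and the trivial valuation. So $\varphi$ is single-valued, subharmonic, and homogeneous of degree $s$.

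Near $\infty$, the functions $g(\eta_j)$ converge locally uniformly to $\varphi+O(1)$. Near $0$ they contribute no flux. By (ii), the circular means of $\varphi$ are bounded above, and by homogeneity they are at most zero. Since $\Delta\varphi=|\zeta|^{-2}(\varphi_{\theta\theta}+s^2\varphi)\ge0$, it follows that $\varphi$ is harmonic.

So on each sector a single set $I$ attains the maximum throughout. Then $F$ has a basis $e_i+\sum_{j\notin I}b_{ij}e_j$, $i\in I$, in which $b_{ij}\ne0$ only if $H_j\le H_i$ on the sector. Complete it by the $e_j$ with $j\notin I$. The weights on $F$ are the same in all sectors, and in these bases the system is reducible.
\end{proof}

We may now assume that $u$ exists. The next lemma describes it at the two ends, where $\xi=\zeta^{\pm1}\to0$. At $\zeta=0$ there is one group, with $c=0$.

\begin{lemma}\label{lem:ends}
Near each end, on slightly smaller sectors,
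\[
u=\bigoplus_{c,a}\big(\re(c\zeta^s)+a\theta+u_{c,a}\big),
\]
along the decomposition of $W$ by the values of $(c_i,a_i)$. In a suitable basis, $u_{c,a}$ is obtained by extension of scalars from a bounded harmonic section for a complex local system with constant monodromy $M_{c,a}$. The transition matrices equal the identity for $l<L$ and $\bigoplus z^{2\pi a}M_{c,a}$ for $l=L$, up to factors $1+\mathsf R$ with $u(\mathsf Rv)\le u(v)-\delta$ for all $v$ and some fixed $\delta>0$.
\end{lemma}

\begin{proof}
At $\infty$, (H2) and Proposition \ref{prop:reg} show that the numbers $\zeta^{1-s}y_i$ have limits. Suppose that $u$ is not split along the groups of equal $c_i$ at points $\zeta_n\to\infty$, with arguments tending to $\theta_0$ inside a sector. Choose $\tau$ such that the numbers $\re(\tau ce^{is\theta_0})$ are distinct for distinct $c$. Being non-split is an open condition, so we may move $\zeta_n$ to make the paths $x\mapsto\zeta_n\exp(\tau x|\zeta_n|^{-s/2})$ avoid the non-regular points. Lemma \ref{lem:split}, with $\Lambda_n=|\zeta_n|^{s/2}$, gives a contradiction.

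Thus $u=\bigoplus(\re(c\zeta^s)+u_c)$, where each $u_c$ is harmonic and bounded on sectors. On overlaps, the entries of $J^l$ between different groups lower $u$ by an amount that tends to infinity. So they contribute only to $\mathsf R$, and $u_c$ is a section for the local system given by the diagonal block.

At either end, the numbers $\xi y_i$ for $u_c$, computed in the coordinate $\xi$, have limits by (H2). Apply Lemma \ref{lem:split} to longer and longer circular arcs on the universal cover. It shows that $u_c=\bigoplus_a(a\theta+u_{c,a})$ near the end.

The first assertion of that lemma, applied to circular and to radial arcs, shows that $\xi y_i\to0$ for $u_{c,a}$. Hence $\xi y_i=O(|\xi|^{\delta'})$ for some $\delta'>0$, and $u_{c,a}$ converges to a point $\chi$. This point is fixed by $M$, the corresponding block of $J^L$ divided by $z^{2\pi a}$. In the basis of (B4), $M$ is a constant invertible matrix $M_{c,a}$ plus a matrix that strictly lowers $\chi$. The two matrices $M$ and $M_{c,a}$ therefore act in the same way near $\chi$. Now (B4) gives the remaining assertions.
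\end{proof}

\subsection{Construction of the local norms}
Define $T\sim s^{-1}\log N$ by $Ne^{-sT}=T$, and relate the two variables by $z=e^{-T}\zeta$. Then $NH_i=T\re(c_i\zeta^s)$. By \eqref{eq:middle}, we need a psh norm on $[\zeta]<e^{\eps T}$ that is within a factor $e^{CT}$ of $|\cdot|_N$.

Evaluated at $z$, a vector $e\in W$ becomes a linear form on the fibre of the bundle, with $\langle x,e_i^l\rangle=x_i^l$. For a filtration $\chi$ with adapted basis $e$, put $|x|_{e,\chi}=\max_i|\lang x,e_i\rangle|e^{-T\chi_i}$. Every $a\in\K$ satisfies $|a(z)|\le Ce^{-T\ord a}|\zeta|^{\ord a}$. Therefore
\begin{equation}\label{eq:compare}
|x|_{e',\chi'}\le C[\zeta]^Ce^{Td(\chi,\chi')}|x|_{e,\chi},
\end{equation}
where $C$ depends only on the two bases. We use finitely many bases, and write $|\cdot|_u$ for any of the norms with $\chi=u(\zeta)$. By \eqref{eq:compare}, these agree with each other up to $C[\zeta]^C$, and with $|\cdot|_N$ up to $e^{CT}$.

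\emph{Near a point $\zeta_0\ne0,\infty$.} By (B4), $u$ comes from a harmonic map to $\B(\C^r)$ in some basis $b$. By Lemma \ref{lem:sector}, this map defines a system with constant jumps centred at $\zeta_0$. Section \ref{sec:const}, with $T$ in place of $N$, gives a psh norm $\|\cdot\|_T$ on a fixed punctured disc, within $|\zeta-\zeta_0|^{\pm C}$ of $|\cdot|_u$. For large $A$, the norm
\[
\max\Big(|\zeta-\zeta_0|^{C+1}\|x\|_T,\ e^{-AT}\max_i|\langle x,b_i\rangle|\Big)
\]
is psh on the whole disc and within $e^{C'T}$ of $|\cdot|_N$. On compact subsets of the punctured disc it is within a factor of $|\cdot|_u$ that does not depend on $T$.

\emph{Near an end.} Apply Lemma \ref{lem:sector} and Section \ref{sec:const} to each $u_{c,a}$. Multiply the resulting norm by
\[
\exp\big(-T\re(c\zeta^s)+a\theta\log|z|\big),
\]
whose logarithm is harmonic, and take the maximum over $c$ and $a$. We obtain a psh norm for the bundle with monodromy $\bigoplus z^{2\pi a}M_{c,a}$. Since $\log|z|=-T+\log|\zeta|$, it is within $[\zeta]^{C}$ of $|\cdot|_u$.

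In this norm the matrices $\mathsf R$ of Lemma \ref{lem:ends} have size at most $C[\zeta]^Ce^{-\delta T}$. This is at most $|z|^{\delta/4}$ when $[\zeta]<e^{\eps T}$, for small $\eps$ and large $T$. So (G1) gives a psh norm for the original bundle, still within $C[\zeta]^C$ of $|\cdot|_u$.

\emph{Conclusion.} Cover the punctured plane by neighbourhoods of the two ends and finitely many of the discs above. Shrink these sets slightly, and remove from each a small closed disc about the centre of every other. On the overlaps the norms now agree up to factors that do not depend on $T$. Then (G3) gives the required norm. This completes the induction and proves Theorem \ref{thm:local}. \qed

\subsection{Asymptotics of the polynomials}
We prove the first formula of \eqref{eq:main}. The second is proved in the same way, with the dual bases and the weights $-H_i$. In each chart put $x_i=\bQ\cdot e_i$ and $|\bQ|_N=\max_i|x_i|e^{-NH_i}$.

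At each point of $\Sigma$, with local coordinate $\xi$, the charts define a system after a substitution, because their bases are algebraic. For fixed $N$ we have $|\bQ|_N=O(|\xi|^{-C})$, with $C$ independent of $N$. At a finite point this holds because $\bQ$ is entire. At $\infty$ it follows from \eqref{eq:growth}, since $v_j$ occurs in $e_i$ only where $\omega_j\le g(e_i)\le H_i+C$.

With the norm of Theorem \ref{thm:local}, the function $\log\|\bQ\|_N+C'\log|\xi|$ is thus subharmonic and bounded above on a punctured disc. It is therefore at most its maximum on a fixed circle. Normalize $\bQ$ so that $|\bQ|_N$ has maximum $1$ outside the discs bounded by these circles, using slightly shrunken charts. Then
\begin{equation}\label{eq:uniform}
|\bQ|_N\le C|\xi|^{-C}\quad\text{near }\Sigma,\qquad\text{uniformly in }N.
\end{equation}

Put $\sigma_i=x_ie^{-NG_i}/\D_i$. On an overlap, $x_i'=a_{ii}x_i+\sum_{j\ne i}a_{ij}x_j$, where only terms with $H_j<H_i$ occur. On the shrunken overlaps, $H_i-H_j\ge c$ away from $\Sigma$ and $H_i-H_j\ge c|\xi|^C$ near it. Fix a small $\eps>0$. By \eqref{eq:uniform}, on $|\xi|\ge N^{-\eps}$ the $\sigma_i$ satisfy the transition relations of a flat unitary line bundle on $\RS^\circ$, up to errors $O(e^{-\sqrt N})$. Its multipliers are those of $e^{-NG}/\D$.

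Join the $\sigma_i$ by a partition of unity, and cut the result off at $|\xi|\asymp N^{-\eps}$. We get a smooth compactly supported section $\sigma$. The form $\bar\partial\sigma$ is $O(N^Ce^{-\sqrt N})$, except in the cutoff region, where it is $O(|\xi|^{-C})$.

Choose $\varphi$ on $\RS^\circ$ such that $i\partial\bar\partial\varphi$ is a smooth area form on $\RS$ and $e^{-\varphi}\asymp|\xi|^{2A'}$ at the punctures. H\"ormander's theorem \cite[VIII.6]{De} gives a solution of $\bar\partial w=\bar\partial\sigma$ with
\[
\|w\,dz\|_{L^2(e^{-\varphi})}\le\|\bar\partial\sigma\wedge dz\|_{L^2(e^{-\varphi})},
\]
the right side being measured in that area form. The estimate does not depend on the flat unitary bundle. For large $A'$ the right side is $O(1/N)$.

So $\Theta=\sigma-w$ is holomorphic, and it is $O(|\xi|^{-A})$ for a fixed $A$. The holomorphic functions $\sigma_i-\Theta_i$ are $O(1/N)$ locally in $L^2$, and hence locally uniformly. By our normalization, the maximum of $|\Theta|$ on a fixed compact set is bounded above and below. Since $\mathcal F_A$ is compact, a further rescaling by a factor bounded above and below puts $\Theta$ in $\mathcal F_A$. This proves Theorem \ref{thm:main}. \qed

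\subsection{Spurious zeros}
In a chart at $\infty$, if $j\ge1$ and $e_{j0}\not\equiv0$, then $\omega_j-\omega_0$ is bounded below on the sector. It therefore tends to $+\infty$ on closed subsectors. So $\gamma=-H_0$ near $\infty$, and $\mu$ has compact support.

Off $\operatorname{supp}\mu\cup\Sigma$, the function $\gamma$ is locally one of the $-H_i$. The other terms of \eqref{eq:P} are then exponentially smaller, by the maximum principle. Every subsequence thus has a further subsequence along which
\[
|P|e^{-N\gamma}\to|e_{i0}\D_i^{-1}\Theta_i|
\]
locally uniformly there, for some $\Theta\in\mathcal F_A$. The limit has at most $\nu_1$ zeros. Near each point of $\Sigma\setminus\operatorname{supp}\mu$ it is at least a positive multiple of $|\xi|^{\nu_1}$. Here $\nu_1$ depends only on $A$, $\D$ and the charts.

Apply Hurwitz's theorem, together with the argument principle on small circles about these points of $\Sigma$. At $\infty$, count $|\bn|-\deg P$ zeros, and recall that $|\bn|-\alpha N$ is bounded. It follows that the number of zeros outside any fixed neighbourhood of $\operatorname{supp}\mu$ is eventually at most some $\nu$, which depends on neither the neighbourhood nor the subsequence. This proves Theorem \ref{thm:zeros}. \qed

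\section{Conclusion}

For any independent system of algebraic weights with polynomial potentials, the multiple orthogonal polynomials obey the scalar boundary value problem that Nuttall's conjecture predicts, with a bounded number of floating zeros. This holds whatever the singularities of the underlying surface, and it removes the $\eps$ from Schmidt's theorem for algebraic power series.

\subsection{Future work}
\begin{itemize}
\item To locate the floating zeros, one must determine the exponents of $\Theta_\bn$ at the punctures. At critical points of the quartic model this should involve the Painlev\'e transcendents discussed in \cite{Bar}.
\item Uniformity in the $\alpha_j$ would give a multiplicative form of Theorem \ref{thm:schmidt}. It requires a version of Theorem \ref{thm:local} for merging singular points.
\item The constant in Theorem \ref{thm:schmidt} comes from compactness arguments. We do not know whether it can be bounded in terms of the degrees of the equations of the $f_j$.
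\end{itemize}

\begin{thebibliography}{99}
\bibitem{AKV} A. I. Aptekarev, A. B. J. Kuijlaars, W. Van Assche, \emph{Asymptotics of Hermite--Pad\'e rational approximants for two analytic functions with separated pairs of branch points (case of genus 0)}, Int. Math. Res. Pap. (2008).
\bibitem{AVY} A. I. Aptekarev, W. Van Assche, M. L. Yattselev, \emph{Hermite--Pad\'e approximants for a pair of Cauchy transforms with overlapping symmetric supports}, Comm. Pure Appl. Math. 70 (2017).
\bibitem{AY} A. I. Aptekarev, M. L. Yattselev, \emph{Pad\'e approximants for functions with branch points: strong asymptotics of Nuttall--Stahl polynomials}, Acta Math. 215 (2015).
\bibitem{Ba} M. Ba\v c\'ak, \emph{Convex Analysis and Optimization in Hadamard Spaces}, De Gruyter, 2014.
\bibitem{Bar} A. Barhoumi, \emph{Asymptotics of polynomials orthogonal with respect to a generalized Freud weight with application to special function solutions of Painlev\'e-IV}, arXiv:2312.11294.
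\bibitem{BM} M. Bertola, M. Y. Mo, \emph{Commuting difference operators, spinor bundles and the asymptotics of orthogonal polynomials with respect to varying complex weights}, Adv. Math. 220 (2009).
\bibitem{BT} M. Bertola, A. Tovbis, \emph{On asymptotic regimes of orthogonal polynomials with complex varying quartic exponential weight}, SIGMA 12 (2016).
\bibitem{BE} S. Boucksom, D. Eriksson, \emph{Spaces of norms, determinant of cohomology and Fekete points in non-Archimedean geometry}, Adv. Math. 378 (2021).
\bibitem{BDM} C. Breiner, B. Dees, C. Mese, \emph{Harmonic maps into Euclidean buildings and non-Archimedean superrigidity}, preprint, 2024.
\bibitem{DM} G. Daskalopoulos, C. Mese, \emph{Infinite energy maps and rigidity}, arXiv:2112.13961.
\bibitem{De} J.-P. Demailly, \emph{Complex Analytic and Differential Geometry}, Institut Fourier, 2012.
\bibitem{GR} A. A. Gonchar, E. A. Rakhmanov, \emph{Equilibrium distributions and the rate of rational approximation of analytic functions}, Mat. Sb. 134 (1987).
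\bibitem{GS} M. Gromov, R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).
\bibitem{KNPS} L. Katzarkov, A. Noll, P. Pandit, C. Simpson, \emph{Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. 336 (2015).
\bibitem{KPSC} A. V. Komlov, R. V. Palvelev, S. P. Suetin, E. M. Chirka, \emph{Hermite--Pad\'e approximants for meromorphic functions on a compact Riemann surface}, Russian Math. Surveys 72 (2017).
\bibitem{KS} N. Korevaar, R. Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. 1 (1993).
\bibitem{KuS} A. B. J. Kuijlaars, G. L. F. Silva, \emph{S-curves in polynomial external fields}, J. Approx. Theory 191 (2015).
\bibitem{LS} A. Lytchak, S. Stadler, \emph{Improvements of upper curvature bounds}, Trans. Amer. Math. Soc. 373 (2020).
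\bibitem{MS} A. Mart\'inez-Finkelshtein, G. L. F. Silva, \emph{Critical measures for vector energy: asymptotics of non-diagonal multiple orthogonal polynomials for a cubic weight}, Adv. Math. 349 (2019).
\bibitem{Nu} J. Nuttall, \emph{Asymptotics of diagonal Hermite--Pad\'e polynomials}, J. Approx. Theory 42 (1984).
\bibitem{Os} C. F. Osgood, \emph{Sometimes effective Thue--Siegel--Roth--Schmidt--Nevanlinna bounds, or better}, J. Number Theory 21 (1985).
\bibitem{Pa} A. Parreau, \emph{Immeubles affines: construction par les normes et \'etude des isom\'etries}, Contemp. Math. 262 (2000).
\bibitem{Ra} M. Ratliff, \emph{The Thue--Siegel--Roth--Schmidt theorem for algebraic functions}, J. Number Theory 10 (1978).
\bibitem{Ri} R. Richberg, \emph{Stetige streng pseudokonvexe Funktionen}, Math. Ann. 175 (1968).
\bibitem{Se} T. Serbinowski, \emph{Boundary regularity of harmonic maps to nonpositively curved metric spaces}, Comm. Anal. Geom. 2 (1994).
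\bibitem{Si} C. Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1 (1988).
\bibitem{St} H. Stahl, \emph{The convergence of Pad\'e approximants to functions with branch points}, J. Approx. Theory 91 (1997).
\bibitem{Su} S. P. Suetin, \emph{Maximum principle and asymptotic properties of Hermite--Pad\'e polynomials}, arXiv:2109.10144.
\bibitem{Wa} J. T.-Y. Wang, \emph{An effective Schmidt's subspace theorem over function fields}, Math. Z. 246 (2004).
\end{thebibliography}

\end{document}
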